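# Survivable network design is polynomial for bounded total demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves capacitated survivable network design exactly, in directed and undirected graphs, in polynomial time whenever the sum of the demands is bounded. This extends the Feldman–Ruhl theorem on directed Steiner networks from reachability to higher connectivity and arbitrary capacities. It settles the open complexity of Fault-Tolerant Path with a fixed number of faults, of Fault-Tolerant Flow with a fixed flow value, and of 2-connected directed Steiner tree with a fixed number of terminals. It also shows that a fixed number of paths can be routed optimally under arbitrary nondecreasing sharing costs. Separately, we prove that Minimum Shared Edges on planar graphs is W[1]-hard in the number of shared edges, answering a question of Fluschnik and Sorge.

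## 1. Introduction

Minimum Shared Edges (MSE) asks for $p$ paths from $s$ to $t$ such that at most $k$ edges lie on more than one path [14]. Fluschnik, Hatzel, Härtlein, Molter and Seidler [11] study it on grid-like graphs. Their motivating question is which links a company should pay for to reach a required throughput. We study that question in the following general form.

**Capacitated Survivable Network Design (Cap-SNDP).** The input consists of:

- a digraph $G=(V,E)$, possibly with parallel arcs;
- costs $c:E\to\mathbb Z_{\ge0}$ and capacities $u:E\to\mathbb Z_{\ge1}$;
- demands $(s_i,t_i,d_i)$ for $i\in I$, with $s_i\ne t_i$ and integers $d_i\ge1$.

A set $F\subseteq E$ is *feasible* if, for each $i$ separately, it supports an $s_i$–$t_i$ flow of value $d_i$. The task is to find a feasible set of minimum cost. Write $n=|V|$, $m=|E|$ and $D=\sum_i d_i$.

### Previously known results

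- **Unit demands.** If every $d_i=1$, the problem is Directed Steiner Network. Feldman and Ruhl [9] solve it in time $n^{O(D)}$. The Steiner tree case goes back to Dreyfus and Wagner [8].
- **Higher connectivity.** Adjiashvili, Hommelsheim, Mühlenthaler and Schaudt [1] describe the complexity of 1-2-connected Directed 2 Steiner Tree as a long-standing open question. This is the unit-capacity case with one source and two sinks of demands 1 and 2. For undirected 2-connected Steiner subgraphs with a fixed number of terminals, Bansal et al. [3] give randomized algorithms that are exact for unit costs and $(1+\epsilon)$-approximate for general costs. Feldmann, Mukherjee and van Leeuwen [10] give algorithms parameterized by the solution size, or by $D$ together with treewidth.
- **One pair with capacities.** Fault-Tolerant Path with $k$ faults is a single-pair case with $D=k+1$. It is polynomial for $k=1$, and for fixed $k$ on acyclic digraphs. In general it has a $k$-approximation [1]. Its complexity was open for every fixed $k\ge2$. Bentert, Fomin, Golovach and Morelle [4] identify this as the only remaining question in their classification. Fault-Tolerant Flow with a fixed flow value had a 2-approximation, and its complexity was also open [1].
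- **MSE.** Here the first use of an edge is free. The problem is polynomial for fixed $p$ [2], and fixed-parameter tractable in $p$ on undirected graphs [12]. It is NP-hard on planar graphs [13] and on subgraphs of grids [11]. Its parameterized complexity in $k$ on planar graphs was left open in [13].

### New results

**Theorem 1.** *Cap-SNDP can be solved exactly and deterministically in time $(n+m+D)^{O(D^6)}$ times a fixed polynomial in the input length.*

Section 6 derives polynomial algorithms for the open cases in the second and third items above. It also covers undirected graphs, vertex-connectivity requirements and general sharing costs.

The form of Theorem 1 cannot be improved much. Bounding only the number of pairs leaves an NP-hard problem, Fault-Tolerant Path [1]. Bounding only the individual demands leaves Steiner tree. Under the Exponential Time Hypothesis (ETH), there is no $f(D)\,n^{o(D)}$ algorithm even for unit demands [6].

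Our second theorem concerns the other natural parameter of MSE.

**Theorem 2.** *MSE on undirected planar graphs is W[1]-hard parameterized by the number $k$ of shared edges. Under ETH it has no $f(k)\,n^{o(\sqrt k)}$ algorithm, for any computable $f$.*

### Idea of the proof of Theorem 1

An optimum $H$ is a union of $D$ paths. On at least one of them, a substantial prefix cannot be joined to a substantial suffix by $D$ cheap arc-disjoint paths. Otherwise we could drop the middles of all the paths at once.

This yields a potential function, called a *wall*, that splits $H$ along few arcs. We split recursively. A new wall replaces an older wall belonging to the same path, so only $2D$ walls are ever active.

The algorithm cannot compute the walls, because they depend on $H$. However, the piece between the active walls can be enclosed, with a small margin, in a vertex set from an explicit family of polynomial size. Dynamic programming over this family finds $H$.

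The only external tools are classical: max-flow min-cut, flow decomposition, and residual graphs of minimum-cost flows.

## 2. Preliminaries

We may assume that $E$ is feasible. Number the arcs $e_1,\dots,e_m$ and replace $c(e_a)$ by $2^m c(e_a)+2^{a-1}$. An optimum for the new costs is an optimum for the old ones. From now on, **all costs are positive and distinct arc sets have distinct costs.**

Paths are simple and directed. For $F\subseteq E$ and $S\subseteq V$, let $F[S]$ be the set of arcs of $F$ with both ends in $S$. An arc *crosses* $S$ if it leaves or enters $S$. The *divergence* of a flow at a vertex is its outflow minus its inflow. An arc set is regarded as a 0/1 flow. An $A$–$B$ path starts in $A$ and ends in $B$.

### Gauges

Let $\ell:E\to\mathbb R_{\ge0}$ and $\pi:V\to\mathbb R$. An arc $e$ from $x$ to $y$ is *$\ell$-steep* if $\pi(y)-\pi(x)>\ell(e)$. The *sublevel sets* of $\pi$ are the sets $\{\pi\le\theta\}$. Since $V$ is finite, each set $\{\pi<\theta\}$ is also a sublevel set.

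Call $\pi$ an **$\ell$-gauge** if each sublevel set is left by at most $D-1$ arcs that are $\ell$-steep.

A non-steep arc $e$ leaves $\{\pi\le\theta\}$ for a set of values $\theta$ of measure at most $\ell(e)$. Hence, for an $\ell$-gauge $\pi$, any $F\subseteq E$ and any $a<b$,

$$\int_a^b \bigl|\{e\in F: e\text{ leaves }\{\pi\le\theta\}\}\bigr|\,d\theta\;\le\;(D-1)(b-a)+\ell(F). \tag{1}$$

Suppose $\pi\le a$ on $A$ and $\pi\ge b$ on $B$, and let $F$ consist of $D$ arc-disjoint $A$–$B$ paths. The integrand is then at least $D$ on $[a,b)$, so

$$\ell(F)\ge b-a. \tag{2}$$

### Linkages

A *linkage* is the arc set $Q$ of fewer than $D$ arc-disjoint paths. It is *$\ell$-minimal* if no arc set with the same divergence has smaller $\ell$-length.

The residual graph $G_Q$ is obtained from $G$ by reversing the arcs of $Q$ and negating their lengths. If $Q$ is $\ell$-minimal, then $G_Q$ has no negative cycle, because augmenting along one would preserve the divergence and reduce the length. We write $\operatorname{dist}_Q$ for distance in $G_Q$.

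**Lemma 3.**

(a) *If $Q$ is an $\ell$-minimal linkage, $X\subseteq V$ and $\lambda\in\mathbb R$, then $h(v)=\min\{\lambda,\operatorname{dist}_Q(X,v)\}$ is an $\ell$-gauge.*

(b) *Let $A,B\subseteq V$ be disjoint and let $\lambda>0$. Suppose there are no $D$ arc-disjoint $A$–$B$ paths of total length at most $D\lambda$. Then there is an $\ell$-minimal linkage $Q$ such that no arc of $Q$ has its head in $A$, and $\operatorname{dist}_Q(A,B)>\lambda$.*

*Proof.* (a) By the triangle inequality, arcs outside $Q$ are not steep. If $xy\in Q$, its reversed copy has nonpositive length, so $h(x)\le h(y)$. Thus each of the at most $D-1$ paths forming $Q$ leaves a sublevel set at most once.

(b) Let $\mu_a$ be the minimum total length of $a$ arc-disjoint $A$–$B$ paths, with $\mu_a=\infty$ if there are none. We have $\mu_0=0$ and $\mu_D>D\lambda$. So some $a<D$ satisfies $\mu_a\le a\lambda$ and $\mu_{a+1}>(a+1)\lambda$.

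Let $Q$ attain $\mu_a$. By starting each path at its last vertex in $A$, we may assume that no arc of $Q$ has its head in $A$. By flow decomposition, every arc set with the divergence of $Q$ contains $a$ arc-disjoint $A$–$B$ paths. So $Q$ is $\ell$-minimal.

Augmenting $Q$ along an $A$–$B$ path of length $x$ in $G_Q$ gives an arc set of length $\mu_a+x$. This set contains $a+1$ arc-disjoint $A$–$B$ paths. Therefore $x\ge\mu_{a+1}-\mu_a>\lambda$. ∎

## 3. The algorithm

Let $q=C_0D^6$ for a sufficiently large absolute constant $C_0$, and let $N=n+m+D$.

For a $c$-minimal linkage $Q$, a set $X\subseteq V$ and a real $\theta$, the sets

$$\{v:\operatorname{dist}_Q(X,v)\le\theta\}\qquad\text{and}\qquad\{v:\operatorname{dist}_Q(v,X)\le\theta\}$$

are an *out-ball* and an *in-ball* with centre $X$. A **region** is an intersection of $D$ out-balls and $D$ in-balls with a common centre of size at most $q$. Each ball may use its own linkage and radius.

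A $c$-minimal linkage is determined by its divergence, and hence by fewer than $D$ pairs of endpoints. It can be computed from them by minimum-cost flow. For fixed $Q$ and $X$ there are at most $n+1$ balls of each kind. So there are $N^{O(q)}$ regions, and we can list them all.

A **boundary** is a tuple $b=(b_i)_{i\in I}$ of vectors in $\mathbb Z^V$ with $\sum_i\|b_i\|_1\le2q$. There are $N^{O(q)}$ boundaries. An arc set *realizes* $b$ if, for every $i$, it supports a flow with divergence $b_i$ within the capacities $u$. This can be tested by maximum flow.

The algorithm keeps an entry $T[R,b]\subseteq E[R]$ for each region $R$ and boundary $b$. Initially all entries are undefined. The *pool* consists of all defined entries together with the empty set.

> **Algorithm.** Perform $m$ rounds. In each round, go through:
>
> - all sets $F_1,F_2$ that were in the pool at the start of the round;
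> - all $Y\subseteq E$ with $|Y|\le q$;
> - all regions $R$ and boundaries $b$.
>
> Put $F=(F_1\cup F_2\cup Y)[R]$. If $F$ realizes $b$, and $T[R,b]$ is undefined or more expensive than $F$, set $T[R,b]=F$.
>
> After the last round, output the cheapest feasible set in the pool.

This runs within the time bound of Theorem 1. It remains to show that the optimum is in the final pool.

## 4. The structure of the optimum

Let $H$ be the unique optimum. For each $i$, decompose an integral $s_i$–$t_i$ flow of value $d_i$ in $H$ into $d_i$ paths, discarding cycles. Let $f_i$ be the sum of these paths. Call all the resulting paths $P_1,\dots,P_D$, and let $W$ be the set of their vertices. Since costs are positive, $H$ is the union of their arc sets.

A *run* of $P_j$ in $S\subseteq V$ is a maximal subpath with all its vertices in $S$. A run may be a single vertex. A region $R$ is **tame** if $P_1,\dots,P_D$ have at most $q$ runs in $R$ in total.

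**Lemma 4.** *Let $R$ be tame. If the algorithm generates $F=H[R]$ for $R$ in some round, then $H[R]$ is in the pool after that round and after all later rounds.*

*Proof.* Let $b_i$ be the divergence of the restriction of $f_i$ to $E[R]$. Each run contributes at most 2 to $\sum_i\|b_i\|_1$. So $b$ is a boundary, and $H[R]$ realizes it.

If $F'\subseteq E[R]$ also realizes $b$, then $(H\setminus E[R])\cup F'$ is feasible: replace each $f_i$ inside $R$ by a flow in $F'$ with the same divergence. Thus $H[R]$ is the unique cheapest subset of $E[R]$ realizing $b$. It is stored in $T[R,b]$ and never replaced. ∎

Fix the constants

$$\varepsilon=\frac1{4D},\qquad \gamma=\frac1{8D^2},\qquad \delta=\gamma\varepsilon=\frac1{32D^3}.$$

### 4.1 Splitting

A **wall** is a $c$-gauge each of whose sublevel sets is left by at most $6D^2$ arcs of $H$. Constant functions are walls, and adding a constant to a wall gives a wall. Along a path, entering and leaving a set alternate. So each $P_j$ crosses any sublevel set of a wall at most $12D^2+1\le13D^2$ times.

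A **frame** specifies, for each $j$, a prefix $A_j$ and a suffix $B_j$ of $P_j$. These are vertex sets and may be empty. An arc $e\in H$ is **live** if, for every $j$ such that $e$ lies on $P_j$, neither end of $e$ is in $A_j\cup B_j$. We write $M$ for the set of live arcs and call $L=c(M)$ the *weight* of the frame. Enlarging a prefix or suffix can only shrink $M$.

**Lemma 5 (splitting).** *For every frame of weight $L>0$ there are an index $j$, a prefix $A\supseteq A_j$ and a suffix $B\supseteq B_j$ of $P_j$, and a wall $\pi$, such that:*

1. *replacing $A_j$ by $A$ gives a frame of weight at most $(1-\varepsilon)L$, and so does replacing $B_j$ by $B$;*
2. *$\pi\le-\gamma L$ on $A$ and $\pi\ge\gamma L$ on $B$.*

*Proof.* **Step 1: trim the paths.** Call $P_j$ *heavy* if its live arcs cost at least $2\varepsilon L$, and *light* otherwise.

For heavy $P_j$, let $A'_j$ be the shortest prefix such that the live arcs of $P_j$ with tail in $A'_j$ cost at least $\varepsilon L$. Let $B'_j$ be the shortest suffix such that the live arcs of $P_j$ with head in $B'_j$ cost at least $\varepsilon L$.

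Each of these two sets contains an end of a live arc of $P_j$. Hence $A'_j\supseteq A_j$ and $B'_j\supseteq B_j$. Property 1 holds for them by construction.

By minimality, the subpath of $P_j$ on $A'_j$ has live cost less than $\varepsilon L$, and so does the subpath on $B'_j$. In particular $A'_j\cap B'_j=\emptyset$, since otherwise these two subpaths would cover the heavy path $P_j$.

Let $K\subseteq H$ consist of all non-live arcs, all arcs of light paths, and the arcs of these two subpaths of each heavy path. Each path contributes live cost less than $2\varepsilon L$ to $K$. Thus $c(K\cap M)<L/2$, and

$$c(K)+L/2<c(H). \tag{3}$$

**Step 2: some middle cannot be bypassed.** Put $\ell=0$ on $H\setminus M$ and $\ell=c$ on all other arcs of $G$. Let $\lambda=L/(2D^2)$. We claim that, for some heavy $P_j$, there are no $D$ arc-disjoint $A'_j$–$B'_j$ paths of total $\ell$-length at most $D\lambda$.

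Suppose instead that such paths exist for every heavy $P_j$, with arc set $N_j$. Let $H'=K\cup\bigcup_jN_j$. Since $\ell=c$ outside $K$, inequality (3) gives

$$c(H')\le c(K)+D^2\lambda=c(K)+L/2<c(H).$$

We obtain a contradiction by showing that $H'$ is feasible. Fix a demand $i$ and a set $S$ with $s_i\in S$ and $t_i\notin S$.

If some heavy $P_j$ has $A'_j\subseteq S$ and $B'_j\cap S=\emptyset$, then at least $D$ arcs of $N_j$ leave $S$. Their total capacity is at least $D\ge d_i$.

Otherwise, every path $P_j$ of demand $i$ leaves $S$ along an arc of $K$:

- if $P_j$ is light, all its arcs are in $K$;
- if $P_j$ is heavy and $A'_j\not\subseteq S$, its subpath on $A'_j$ starts at $s_i\in S$ and must leave $S$;
- if $P_j$ is heavy and $B'_j\cap S\ne\emptyset$, its subpath on $B'_j$ ends at $t_i\notin S$ and must leave $S$.

Each arc $e$ lies on at most $u(e)$ of these $d_i$ paths. So the arcs of $K$ leaving $S$ have total capacity at least $d_i$. By max-flow min-cut, $H'$ is feasible. This proves the claim.

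**Step 3: build the wall.** Take $j$ as in the claim, and put $A=A'_j$ and $B=B'_j$. By Lemma 3 there is an $\ell$-gauge $h=\min\{\lambda,\operatorname{dist}_Q(A,\cdot)\}$ with $h\le0$ on $A$ and $h=\lambda$ on $B$.

Let $\nu(\theta)$ be the number of arcs of $H$ leaving $\{h\le\theta\}$. Since $\ell(H)=L=2D^2\lambda$, inequality (1) gives $\int_0^\lambda\nu\le3D^2\lambda$. Hence the set

$$\Gamma=\{\theta\in[0,\lambda):\nu(\theta)\le6D^2\},$$

which is a finite union of intervals, has measure at least $\lambda/2$.

Let $\varphi(x)$ be the measure of $\Gamma\cap(-\infty,x)$, and define

$$\pi(v)=\varphi(h(v))-\lambda/4.$$

As $\lambda/4=\gamma L$, property 2 holds.

It remains to show that $\pi$ is a wall. Let $S\ne\emptyset,V$ be a sublevel set of $\pi$. Put $a=\max_S h$ and $b=\min_{V\setminus S}h$. Then $\varphi(a)<\varphi(b)$, so there is some $\theta\in\Gamma\cap[a,b)$, and $S=\{h\le\theta\}$. Therefore at most $6D^2$ arcs of $H$ leave $S$.

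Finally, $\varphi$ is nondecreasing and 1-Lipschitz, and $\ell\le c$. So every arc that is $c$-steep for $\pi$ is $\ell$-steep for $h$. At most $D-1$ such arcs leave $S$. ∎

### 4.2 Enclosing a cell in a region

A **cell** consists of a frame, of weight $L$, and walls $\alpha_j,\beta_j$ for $j=1,\dots,D$, such that

$$\alpha_j<-\gamma L\ \text{ on }A_j,\qquad \beta_j>\gamma L\ \text{ on }B_j. \tag{4}$$

Its *core* $Z$ and its *neighbourhood* $U\supseteq Z$ are

$$Z=\{v\in W:\ \alpha_j(v)\ge0\text{ and }\beta_j(v)\le0\text{ for all }j\},$$

$$U=\{v\in W:\ \alpha_j(v)\ge-\delta L\text{ and }\beta_j(v)\le\delta L\text{ for all }j\}.$$

Since $\delta\le\gamma$, the set $U$ avoids every $A_j$ and $B_j$. Hence

$$H[Z]\subseteq H[U]\subseteq M. \tag{5}$$

Each of $Z$ and $U$ is cut out of $W$ by $2D$ sets, each a sublevel set of a wall or the complement of one. So each path $P_j$ has $O(D^3)$ runs in $Z$ and $O(D^3)$ runs in $U$. All implied constants in this section are absolute and independent of $C_0$.

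**Lemma 6 (enclosure).** *For every cell of weight $L>0$ there is a tame region $R$ with $Z\subseteq R\cap W\subseteq U$.*

*Proof.* If $Z=\emptyset$, take the empty centre, which gives $R=\emptyset$. Otherwise put

$$\rho=\frac{\delta L}{2D}=\frac{L}{64D^4}.$$

**The centre.** Cut every run in $Z$ greedily into vertex-disjoint subpaths of cost at most $\rho$. Each piece other than the last one of its run costs more than $\rho$ when taken together with the arc that follows it. By (5), the runs of one path cost at most $L$ in total. So each path yields $O(D^3)+L/\rho=O(D^4)$ pieces.

Let $X\subseteq Z$ be the set of endpoints of all pieces. Then $|X|=O(D^5)$. Every vertex of $Z$ can be reached from $X$, and can reach $X$, along a path in $H[Z]$ of cost at most $\rho$.

**The out-balls.** Fix $j$ and let $S_j=\{v\in V:\beta_j(v)>\delta L\}$. Since $\beta_j\le0$ on $Z$, inequality (2) shows that any $D$ arc-disjoint $Z$–$S_j$ paths cost more than $\delta L=D\cdot2\rho$.

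Lemma 3(b) gives a $c$-minimal linkage $Q$ with $\operatorname{dist}_Q(Z,S_j)>2\rho$, none of whose arcs has its head in $Z$. In particular, all arcs of $H[Z]$ are unchanged in $G_Q$. Thus $\operatorname{dist}_Q(X,\cdot)$ is at most $\rho$ on $Z$ and exceeds $2\rho$ on $S_j$.

Apply (1) to the $c$-gauge $\min\{2\rho,\operatorname{dist}_Q(X,\cdot)\}$, the arc set $M$ and the interval $[\rho,2\rho]$. It shows that, for some $\theta\in[\rho,2\rho)$, the out-ball

$$R_j^+=\{v:\operatorname{dist}_Q(X,v)\le\theta\}$$

is left by at most $D-1+L/\rho\le65D^4$ live arcs. This ball contains $Z$, and $\beta_j\le\delta L$ on it.

**The in-balls.** Reverse all arcs of $G$. In the reversed graph, $-\alpha_j$ is a $c$-gauge that is nonpositive on $Z$. The same argument therefore gives an in-ball $R_j^-$ of $G$ with centre $X$. It contains $Z$, it is entered by at most $65D^4$ live arcs, and $\alpha_j\ge-\delta L$ on it.

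**The region.** Let $R=\bigcap_j(R_j^+\cap R_j^-)$. Then $Z\subseteq R\cap W\subseteq U$.

Fix a path $P$ among $P_1,\dots,P_D$ and one of the $2D$ balls. The runs of $P$ in $U$ consist of live arcs. In one of the two directions they therefore cross the ball at most $65D^4$ times in total. Within each run the two directions alternate, and there are $O(D^3)$ runs. So these runs cross the ball $O(D^4)$ times altogether.

Every run of $P$ in $R$ begins either at the first vertex of a run in $U$, or immediately after one of these crossings for one of the balls. Hence $P$ has $O(D^5)$ runs in $R$, and the $D$ paths have $O(D^6)$ runs in total. For sufficiently large $C_0$, the set $R$ is a tame region. ∎

## 5. Proof of Theorem 1

We prove the following statement by induction on $a\in\{0,\dots,m\}$.

> For every cell with at most $a$ live arcs and with core $Z$, after round $a$ and after every later round, the pool contains a set $F$ with $H[Z]\subseteq F\subseteq H$.

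If the cell has no live arcs, then $H[Z]=\emptyset$ by (5), and $F=\emptyset$ works. This includes the case $a=0$.

Now let the cell have weight $L>0$, core $Z$ and neighbourhood $U$. Apply Lemma 5 to its frame to obtain $j,A,B,\pi$. Relax all the walls by replacing each $\alpha_l$ with $\alpha_l+\delta L$ and each $\beta_l$ with $\beta_l-\delta L$. From this relaxed system form two children:

- in the first, replace $B_j$ by $B$ and its wall by $\pi$;
- in the second, replace $A_j$ by $A$ and its wall by $\pi$.

Each child has weight $L'\le(1-\varepsilon)L$, and hence at most $a-1$ live arcs. Each child also satisfies (4). For the relaxed walls this follows from

$$\gamma L-\delta L=\gamma(1-\varepsilon)L\ge\gamma L'.$$

For $\pi$ it follows from Lemma 5 and $\gamma L>\gamma L'$. So both children are cells. Their cores satisfy

$$Z_1\supseteq U\cap\{\pi\le0\},\qquad Z_2\supseteq U\cap\{\pi\ge0\}.$$

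By induction, at the start of round $a$ the pool contains sets $F_1,F_2\subseteq H$ with $H[Z_1]\subseteq F_1$ and $H[Z_2]\subseteq F_2$. Let $Y$ be the set of arcs of $H$ that cross $\{\pi\le0\}$. Since $\pi$ is a wall, $|Y|\le13D^3\le q$. We have

$$H[U]\subseteq F_1\cup F_2\cup Y\subseteq H.$$

Let $R$ be the tame region that Lemma 6 gives for the parent cell. Since $R\cap W\subseteq U$, it follows that

$$(F_1\cup F_2\cup Y)[R]=H[R].$$

So the algorithm generates $H[R]$ in round $a$. By Lemma 4 this set stays in the pool. It contains $H[Z]$, which completes the induction.

Finally, take the cell in which all prefixes and suffixes are empty and all walls are zero. It has $|H|\le m$ live arcs, and its core is $W$. Hence $H$ is in the pool after round $m$. ∎

## 6. Consequences

**Corollary 7.** *Survivable network design is polynomial-time solvable for any fixed number of terminals and any fixed maximum requirement. This holds in directed and undirected graphs, and for edge-, element- and vertex-connectivity. In particular, it holds for $d$-connected directed Steiner tree with fixed $d$ and a fixed number of terminals.*

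*Proof.* The total demand is bounded. Directed edge-connectivity is Cap-SNDP with unit capacities. The other cases follow by standard transformations.

Replace an undirected edge $e=vw$ by new vertices $x,y$ and an arc $xy$ with the cost and capacity of $e$. Add free arcs $vx,wx,yv,yw$ of capacity $D$.

For vertex-connectivity, split each original vertex $v$ into a free arc $v^-v^+$ of capacity 1, with incoming arcs at $v^-$ and outgoing arcs at $v^+$. Route demand $i$ from $s_i^+$ to $t_i^-$. For element-connectivity, give the split arcs of terminals capacity $D$ instead. ∎

In the next two problems, from [1], each arc is *safe* or *vulnerable*. Fault-Tolerant Path asks for a cheapest subgraph that retains an $s$–$t$ path after any $k$ vulnerable arcs fail. Fault-Tolerant Flow asks for a cheapest subgraph that retains $d$ arc-disjoint $s$–$t$ paths after any one vulnerable arc fails.

**Corollary 8.** *Fault-Tolerant Path is polynomial for every fixed $k$, and Fault-Tolerant Flow is polynomial for every fixed $d$. Both statements hold in directed and undirected graphs and extend to any fixed number of terminal pairs.*

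*Proof.* The first problem requires every $s$–$t$ cut to contain a safe arc or at least $k+1$ arcs. As in [1], give vulnerable arcs capacity 1 and safe arcs capacity $k+1$, and use demand $k+1$.

The second problem requires every cut to contain at least $d$ safe arcs or at least $d+1$ arcs. Following Boyd et al. [5], give vulnerable arcs capacity $d$ and safe arcs capacity $d+1$. A cut meets the requirement exactly when its capacity is at least $d(d+1)$.

For several pairs, use one demand per pair. For undirected graphs, use the edge gadget above. ∎

**Corollary 9.** *Fix $p$. Give each edge $e$ of a directed or undirected graph a nondecreasing cost function $g_e:\{0,\dots,p\}\to\mathbb Z_{\ge0}\cup\{\infty\}$ with $g_e(0)=0$. In polynomial time one can find $p$ paths from $s$ to $t$ minimizing $\sum_e g_e(x_e)$, where $x_e$ is the number of paths using $e$.*

*Proof.* Replace each arc $e$ by $p$ stages in series. For an undirected edge, do this to the arc $xy$ of its gadget. Stage $a$ has two parallel arcs:

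- a free arc of capacity $a-1$, omitted if $a=1$;
- an arc of capacity $p$ and cost $g_e(a)-g_e(a-1)$, omitted if $g_e(a)=\infty$.

Given the free arcs, the series can carry $x$ units exactly when the second arc is bought in each of the stages $1,\dots,x$. This costs $g_e(x)$. Apply Theorem 1 with one demand of value $p$. ∎

MSE is the case in which $g_e(x)=1$ for $x\ge2$ and $g_e(x)=0$ otherwise. Corollary 9 also covers fixed-charge flow, and MSE combined with path lengths and capacities. It needs neither convexity nor concavity.

## 7. Proof of Theorem 2

The notation in this section is independent of the preceding sections.

We reduce from binary constraint satisfaction on the $K\times K$ grid, with $K\ge2$. Each grid vertex takes a value in $\{1,\dots,N\}$, and each grid edge has a nonempty list of allowed pairs. This problem contains Grid Tiling. It is therefore W[1]-hard in $K$ and has no $f(K)N^{o(K)}$ algorithm under ETH [7, Chapter 14].

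### Step 1: difference constraints

Put $w=2K$, $T=3K$ and $\Lambda=N^4$. We construct nonempty sets $S^i_j$ of integers in $[-\Lambda,\Lambda]$, for $1\le i\le T$ and $1\le j\le w$. The grid instance will be satisfiable exactly when there are integers $z^i_j$ with

$$z^i_0=z^i_w=0,\qquad z^i_j-z^i_{j-1}\in S^i_j,\qquad z^i_j=z^{i+1}_j\ \text{ if }i<T\text{ and }i+j\text{ is even}. \tag{6}$$

Call $i$ the layer and $j$ the column. Represent the grid vertex $(a,b)$ by $z^i_j$ with $i=a+b+K$ and $j=a-b+K$. Then $i+j$ is even, so this unknown is copied to layer $i+1$. There it is adjacent to the unknowns representing $(a+1,b)$ and $(a,b+1)$. Thus each grid edge corresponds to its own difference constraint.

Give $(a,b)$ the colour $\kappa=(a\bmod2)+2(b\bmod2)$, and encode its value $x$ as $xN^\kappa$. For a constraint corresponding to a grid edge, let $S^i_j$ consist of the differences of the codes of its allowed pairs. Let every other $S^i_j$ contain all integers in $[-\Lambda,\Lambda]$.

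A satisfying assignment gives a solution of (6), with all unused unknowns set to zero.

Conversely, given a solution of (6), choose for each grid edge an allowed pair producing its difference. Summing the differences around a unit square gives

$$\sum_v\pm(x_v-x'_v)N^{\kappa(v)}=0,$$

where $x_v,x'_v$ are the values that the two edges at the corner $v$ assign to $v$. The four colours are distinct and $|x_v-x'_v|<N$, so every term vanishes. The edges at any grid vertex are linked through unit squares, so they all assign it the same value. This gives a satisfying assignment.

### Step 2: the planar network

Put $C=4w\Lambda$. For each $(i,j)$, list the set $(-1)^iS^i_j$ as $\sigma_1<\dots<\sigma_r$. Build a gadget with two undirected *rails* $x_0x_1\dots x_{r+1}$ and $y_0y_1\dots y_{r+1}$. The rail edges have these capacities:

- $x_{a-1}x_a$ has capacity $C-\sigma_a$, for $1\le a\le r$;
- $y_ay_{a+1}$ has capacity $C+\sigma_a$, for $1\le a\le r$;
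- $x_rx_{r+1}$ and $y_0y_1$ have capacity $2w\Lambda$.

For $1\le a\le r$, add a *rung* $x_ay_a$ with *label* $\sigma_a$.

Draw the gadget in a box, with $x_0$ at the top, $x_{r+1}$ on the right, $y_{r+1}$ at the bottom and $y_0$ on the left. The rails are parallel diagonals, so there are no crossings. Arrange the boxes in $T$ layers and $w$ columns, and identify facing vertices of adjacent boxes.

Call the top and bottom vertices *hubs*. Between layers $i$ and $i+1$, merge the hubs of columns $j$ and $j+1$ whenever $i+j$ is odd. Merge all top hubs of layer 1 into $s$, and all bottom hubs of layer $T$ into $t$. The network is planar.

Set $k=wT=6K^2$. Let $J$ be one more than the number of rungs, and set $p=JwC$. Using the bundles of [13], replace each rail edge of capacity $g$ by $Jg$ internally disjoint paths of length $k+1$. Rungs remain single edges. This is a planar MSE instance of polynomial size.

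Call a set of rungs *good* if the capacitated network has an $s$–$t$ flow of value $wC$ when these rungs have infinite capacity and all other rungs are deleted.

**The MSE instance is solvable if and only if there is a good set of at most $k$ rungs.** Given such a set, scale an integral flow by $J$ and decompose it into paths. Only the chosen rungs need to be shared.

Conversely, a solution can share only rungs, since sharing one edge of a subdivided path shares all its $k+1$ edges. Discard the routes that use an unshared rung. There are fewer than $J$ of them. After division by $J$, the remaining routes give a flow of value greater than $wC-1$. All finite capacities are integers, so the shared rungs form a good set.

### Step 3: good sets correspond to solutions of (6)

Suppose (6) has a solution. In gadget $(i,j)$, choose the rung with label

$$\sigma^i_j=(-1)^i(z^i_j-z^i_{j-1}).$$

The chosen labels in each layer sum to zero. Send $C-\sigma^i_j$ units from the top hub to the chosen rung, and $C+\sigma^i_j$ units from that rung to the bottom hub. The ordering of the labels ensures that the capacities suffice.

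Between the chosen rungs of columns $j$ and $j+1$, send the signed amount $-2\sum_{l\le j}\sigma^i_l$ to the right along the unused parts of the rails. Its absolute value is at most $2w\Lambda$, which is at most every rail capacity. Flow is now conserved inside each layer.

A hub between layers $i$ and $i+1$ spans columns $j+1,\dots,j'$, where $z^i_j=z^{i+1}_j$ and $z^i_{j'}=z^{i+1}_{j'}$. Over these columns $\sum\sigma^i_l=-\sum\sigma^{i+1}_l$, so flow is conserved at the hub. The flow has value $wC$, and the $k$ chosen rungs form a good set.

Conversely, take a good set of at most $k$ rungs and a corresponding flow of value $wC$. Suppose some gadget has no chosen rung. Then its edge $x_rx_{r+1}$, together with the edges $x_0x_1$ of the other gadgets in its layer, forms an $s$–$t$ cut. This cut has capacity at most

$$2w\Lambda+(w-1)(C+\Lambda)<wC,$$

a contradiction. There are $k$ gadgets, so each has exactly one chosen rung $x_ay_a$. Call its label $\sigma^i_j$.

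In layer $i$, the edges $x_{a-1}x_a$ just before the chosen rungs form a cut of capacity $wC-\sum_j\sigma^i_j$. The edges $y_ay_{a+1}$ just after them form a cut of capacity $wC+\sum_j\sigma^i_j$. Hence $\sum_j\sigma^i_j=0$, and both cuts are saturated. So gadget $(i,j)$ takes exactly $C-\sigma^i_j$ units from its top hub and delivers exactly $C+\sigma^i_j$ units to its bottom hub.

Define $z^i_j=(-1)^i\sum_{l\le j}\sigma^i_l$. The first two conditions of (6) hold. If $i<T$ and $i+j$ is even, no hub below layer $i$ spans both columns $j$ and $j+1$. Conservation at the hubs of columns $1,\dots,j$ then gives

$$\sum_{l\le j}\sigma^i_l=-\sum_{l\le j}\sigma^{i+1}_l,$$

which is the third condition.

The reduction is therefore correct. Since $k=6K^2$, both claims of Theorem 2 follow. ∎

## 8. Open questions

The exponent $O(D^6)$ has not been optimized, and the algorithm is not practical. It remains open whether the exponent can be reduced to $O(D)$, which would match the lower bound. We also do not know whether planar MSE can be solved in time $n^{O(\sqrt k)}$. The questions of [11] about narrow grids and grids with few missing edges are not addressed here.
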